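\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{ques}[theorem]{Question}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\dev}{\operatorname{dev}}

\begin{document}

\title{A Constant-Cost Protocol for the Gilmer--Kouck\'y--Saks Communication Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gilmer, Kouck\'y and Saks, and independently Drucker, introduced a communication game as an approach to the sensitivity conjecture. Alice fills an array of $n$ bits in an order chosen by an adversary, the adversary supplies the last bit, and Bob, who sees only the finished array, must name a small set containing the location that was filled last. They asked whether this set must have size $n^{\Omega(1)}$. The best previous upper bound was $O(n^{0.4693})$.

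We show that a set of constant size, independent of $n$, is enough. This answers the question in the negative and determines the cost of the game up to a constant factor. It also settles the expected cost and conditional entropy variants of the question. Our constant is very large; for the variant with three symbols we give a short protocol of cost $32$, where the previous bound was $O(\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Communication Game}
We study the following game $G_n$, due to Gilmer, Kouck\'y and Saks \cite{gks} and to Drucker \cite{drucker}. An array has $n$ \emph{locations}, indexed by $[n]=\{1,\ldots,n\}$ and all empty at first. An adversary picks an ordering $\sigma_1,\ldots,\sigma_n$ of the locations and a bit $b$. The locations \emph{arrive} one at a time in this order. When $\sigma_i$ arrives, for $i<n$, Alice permanently writes a bit there, knowing only $\sigma_1,\ldots,\sigma_i$. The last location $\sigma_n$ receives the bit $b$. Bob is shown the resulting array $x\in\{0,1\}^n$ and nothing else, and he has to output a set $J(x)\subseteq[n]$ with $\sigma_n\in J(x)$.

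A \emph{protocol} is a pair of deterministic strategies for Alice and Bob that meets this requirement for all $\sigma$ and $b$. Its \emph{cost} is the largest set that Bob ever outputs, measured by cardinality, and $C(n)$ denotes the least cost of a protocol for $G_n$.

The basic example is the AND-OR protocol of \cite{gks}. The locations are divided into about $\sqrt n$ blocks of size about $\sqrt n$, and Alice writes a 1 exactly when the arriving location completes its block. If some block of $x$ has no 1, then $\sigma_n$ is in that block. Otherwise $\sigma_n$ holds one of the 1's. Hence $C(n)\le\lceil\sqrt n\,\rceil$. The central question of \cite{gks}, for which Drucker conjectured a positive answer, is whether some power of $n$ is unavoidable.

\begin{ques}[\cite{gks,drucker}]\label{q:main}
Does $C(n)$ grow at least as fast as $n^{\delta}$ for some fixed $\delta>0$?
\end{ques}

Our main result is that $C(n)$ is bounded.

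\begin{theorem}\label{thm:main}
For every $n$, $C(n)\le 2^{169}$.
\end{theorem}

We have not tried to optimize the constant. The protocol is deterministic, but the codes it uses come from a probabilistic existence argument, and we make no claim about computational efficiency.

\subsection{Connection to the Sensitivity Conjecture}
Write $s(f)$ for the sensitivity of a boolean function $f$ and $\deg(f)$ for its degree as a real multilinear polynomial. The interest of Question~\ref{q:main} came from the inequality $s(f)\ge C(\deg(f))$, proved in \cite{gks}. A positive answer would therefore have given the sensitivity conjecture, which says that $\deg(f)$ is at most polynomial in $s(f)$. Huang \cite{huang} later proved $\deg(f)\le s(f)^2$ by a spectral argument. His theorem gives no lower bound on $C(n)$, because a protocol need not come from a boolean function.

Gilmer, Kouck\'y and Saks pointed out that the conjecture might be true even though the game has very cheap protocols. Theorem~\ref{thm:main} shows that this is what happens: the inequality $s(f)\ge C(\deg(f))$ never yields more than a constant lower bound on sensitivity.

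\subsection{Background on the Cost of the Game}
The first improvement on the AND-OR protocol was the bound $(1-\varepsilon)\sqrt n$ of \cite{gks}. Szegedy \cite{szegedy} showed that protocols can be composed, so that $C(nn')\le C(n)C(n')$, and that $C(30)\le5$. This gives $C(n)=O(n^{0.4732})$. Computer searches for better small protocols lowered the exponent to $0.4696$ (Ingram \cite{ingram}) and then to $0.4693$ (Petrenko \cite{petrenko}), which to our knowledge was the best bound before this work. In the other direction, Szegedy proved $C(5)\ge3$. Growing lower bounds are known for two restricted classes \cite{gks}: $\lfloor\sqrt n\rfloor$ for monotone protocols and $\frac12\log_2 n$ for assignment oblivious protocols.

Three variants of the game are also considered in \cite{gks}. With an alphabet of three symbols there is a protocol of cost $O(\log n)$, and each two further symbols allow another iteration of the logarithm. For random $\sigma$ and $b$, the conditional entropy of $\sigma_n$ given $x$ can be made $O(\log\log n)$. The third variant asks whether the \emph{expected} size of $J(x)$ must be $n^{\Omega(1)}$, and it was left open.

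Our construction uses several ideas from this earlier work. In the $(1-\varepsilon)\sqrt n$ protocol of \cite{gks}, Alice commits to a codeword on the unfilled locations and plays a second protocol on top of it, so that Bob can remove the second protocol as noise. The protocols of \cite{gks} for larger alphabets recurse on the set of unfilled locations and use a graph coloring as a checksum. Szegedy's composition treats a whole block as one symbol. Finally, our Lemma~\ref{lem:code} is a random binning argument of the kind used for memories with defective cells and for channels whose state is known to the encoder \cite{kt,tsybakov,gp}. What is new is a way of nesting an unbounded number of such codes over two symbols, with no loss from one level to the next.

\subsection{Outline of the Paper}
Section~\ref{sec:codes} contains the facts about codes that we need. In Section~\ref{sec:ternary} we give the protocol of cost 32 for three symbols, which shows the recursion in its simplest form. Section~\ref{sec:binary} proves Theorem~\ref{thm:main}; it depends only on Section~\ref{sec:codes}. In Section~\ref{sec:variants} we draw consequences for the other variants of Question~\ref{q:main}.

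\section{Facts about Codes}\label{sec:codes}

Distance always means Hamming distance, and $\eu$ is the base of the natural logarithm. Let $q\ge2$ and let $s$ be a real number with $0<s\le N$. A ball of radius $s$ among the words of length at most $N$ (the length being fixed) over $q$ symbols has size at most
\begin{equation}\label{eq:ball}
\sum_{i\le s}\binom Ni(q-1)^i\le\left(\frac{\eu(q-1)N}{s}\right)^{s}.
\end{equation}
To see this, put $\theta=s/((q-1)N)\le1$. Then $\theta^s$ times the sum is at most $(1+(q-1)\theta)^N\le\eu^s$.

We will also use the following consequence of greedy coloring. If balls of radius $s$ have size at most $V$, then the words can be colored with $V$ colors so that distinct words at distance at most $s$ have distinct colors.

In the binary protocol Alice will have many words to choose from, and she will want Bob to learn both her word and a short message about it. The message depends on which word she chooses. The next lemma arranges this. Given an alphabet $\Sigma$ and a finite set $\Lambda$ of \emph{labels}, a \emph{request} is a set $Z\subseteq\Sigma^m$ together with a function $f:Z\to\Lambda$.

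\begin{lemma}\label{lem:code}
Let $d\ge0$ be an integer and let $V$ be the size of a ball of radius $d$ in $\Sigma^m$. Suppose we are given at most $M$ requests $(Z,f)$, each with $|Z|>4V^3|\Lambda|\ln M$. Then there are a code $\cC\subseteq\Sigma^m$ and a map $\lambda:\cC\to\Lambda$ such that
\begin{enumerate}[(i)]
\item distinct words of $\cC$ are at distance greater than $d$, and
\item for each given request $(Z,f)$, some $z\in Z\cap\cC$ has $\lambda(z)=f(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Select each word of $\Sigma^m$ with probability $p=1/(2V)$ and give each word $z$ a uniformly random label $\lambda(z)$, all choices being independent. Let $\cC$ consist of the selected words that have no other selected word within distance $d$. Then (i) holds.

Fix a request $(Z,f)$. For $z\in Z$, let $A_z$ be the event that $z\in\cC$ and $\lambda(z)=f(z)$. It depends only on the choices made in the ball of radius $d$ about $z$, and
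\[
\Pr[A_z]=\frac{p(1-p)^{V-1}}{|\Lambda|}\ge\frac{p(1-pV)}{|\Lambda|}=\frac1{4V|\Lambda|}.
\]
Let $Z'$ be a maximal subset of $Z$ whose pairwise distances exceed $2d$. A ball of radius $2d$ has at most $V^2$ elements, so $|Z'|\ge|Z|/V^2$. The balls of radius $d$ about the words of $Z'$ are disjoint, so the events $A_z$ for $z\in Z'$ are independent. The probability that all of them fail is at most $\exp(-|Z|/(4V^3|\Lambda|))<1/M$. By the union bound, (ii) holds with positive probability.
\end{proof}

\section{A Protocol for Three Symbols}\label{sec:ternary}

In this section Alice writes symbols from $\{0,1,2\}$, and the adversary may put any of the three symbols in the last location.

\begin{theorem}\label{thm:ternary}
For every $n$, the game with three symbols has a protocol of cost at most $32$.
\end{theorem}

\begin{proof}
We show by induction on $j\ge1$ that on any set $U$ of at most $32^j$ locations there is a protocol of cost at most 32 whose final array always has at most $32^{j-1}$ nonzero entries. For $j=1$, Alice writes only 0's and Bob outputs $U$.

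Assume the statement for $j$, put $t=32^j$ and $s=t/16$, and let $|U|\le32t$. We may assume $|U|>t$, since otherwise the induction hypothesis applies directly.

\begin{claim}
There are words $c_S\in\{0,1,2\}^U$, one for each $t$-element set $S\subseteq U$, such that $c_S$ has support exactly $S$ and any two of the words are at distance greater than $s$.
\end{claim}

\begin{proof}
Choose the words one at a time. There are $2^t$ candidates for $c_S$. An earlier word $c_{S'}$ can be within distance $s$ of a candidate only if $|S\triangle S'|\le s$, and by \eqref{eq:ball} there are at most $(512\eu)^s$ such sets $S'$. The candidates excluded by one such word lie in a ball of radius $s$ in $\{1,2\}^S$, so there are at most $(16\eu)^s$ of them. Since $\eu^2<8$, the number of excluded candidates is at most $(2^{13}\eu^2)^s<2^{16s}=2^t$.
\end{proof}

Using the induction hypothesis, fix a protocol $\Pi_S$ on each $t$-element set $S\subseteq U$. Alice writes 0's until $t$ locations remain empty. If these form the set $S$, she continues with $\Pi_S$, adding to each symbol the corresponding entry of $c_S$ modulo 3. The final array is $x=c_S+x'$, where $x'$ is a possible final array of $\Pi_S$, extended by 0's. Thus $x$ has at most $t=32^j$ nonzero entries, as required. Also $x'$ has at most $t/32=s/2$ nonzero entries, so $c_S$ is the only one of our words within distance $s/2$ of $x$. Bob therefore recovers $S$ and $x'$, and he outputs the set that $\Pi_S$ prescribes for $x'$.
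\end{proof}

The same bound holds for any larger alphabet. Alice uses only three of the symbols, and any other symbol reveals $\sigma_n$.

\section{A Protocol with Constant Cost}\label{sec:binary}

The proof of Theorem~\ref{thm:ternary} relied on having many words with support $S$. The support told Bob which locations were still empty, and the freedom of choice paid for error correction. With two symbols there is only one word with support $S$, so this freedom has to come from somewhere else.

Here is an informal description of where we find it. We group the locations into blocks of constant size, and Alice aims for a prescribed number of 1's in each block, namely 1, 2 or 3. She places these 1's as late as she can. When only a small fraction of the blocks are unfinished, she changes her plan. A block with at least three empty locations can still reach either of the other two counts, so it behaves like a location in the ternary game. In a block with one or two empty locations, Alice can instead choose whether to fall one short of the prescribed count. Bob can see such a shortfall, but he cannot see the locations that caused it. Alice therefore uses only blocks whose empty locations lie in the same small part of the block, and she tells Bob which part. In both cases she obtains enough free choices to protect the new plan against all later changes.

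\subsection{The Game on a Board}
Throughout this section,
\[
g=2^{14}\qquad\text{and}\qquad B=g^6.
\]
A \emph{board} $\cP$ is a finite nonempty family of disjoint sets of positive integers, called \emph{blocks}, in which each block $P$ has a \emph{target} $r_P\in\{1,2,3\}$ and $r_P\le|P|\le B$. The union of the blocks is the set $U(\cP)$ of locations of the board. A \emph{start} is a partial assignment to $U(\cP)$ in which every filled location holds 0 and every block $P$ has at least $r_P$ empty locations.

In the \emph{game on $\cP$}, both players know the board, and the adversary chooses a start and shows it to Alice only. The empty locations then arrive in some order. As in $G_n$, Alice fills all but the last one, the adversary fills the last one, and Bob must output a set containing it after seeing the final array $x\in\{0,1\}^{U(\cP)}$. A protocol has to work for every start. We write $w_P(x)$ for the number of 1's of $x$ in $P$, and we define the \emph{deviation} of $x$ to be
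\[
\dev_{\cP}(x)=\sum_{P\in\cP}|w_P(x)-r_P|.
\]

Alice's \emph{default rule} is to write a 1 in an arriving location of $P$ if $P$ has at most $r_P$ empty locations, counting the arriving one, and to write a 0 otherwise. When all targets are 1, this is her rule in the AND-OR protocol. As long as she has followed the default rule from a start,
\begin{equation}\label{eq:default}
\text{a block $P$ with $a$ empty locations contains exactly $\max(0,r_P-a)$ 1's.}
\end{equation}

\begin{theorem}\label{thm:board}
Every board $\cP$ with $m$ blocks has a protocol of cost at most $2B^2$ in which every final array $x$ satisfies $\dev_{\cP}(x)\le 3m/g^3+1$.
\end{theorem}

Theorem~\ref{thm:main} follows at once. Divide $[n]$ into blocks of size at most $B$, give each the target 1, and use the start in which every location is empty. The cost is at most $2B^2=2^{169}$.

We prove Theorem~\ref{thm:board} by induction on $m$. If $m\le2B$, Alice follows the default rule and Bob outputs $U(\cP)$, which has at most $2B^2$ elements. By \eqref{eq:default} the deviation would be 0 if the last location also followed the rule, so it is at most 1.

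For the rest of the section let $m>2B$, and fix a protocol satisfying the theorem for every board with fewer than $m$ blocks. Put $U=U(\cP)$ and
\[
u=m/B>2,\qquad k=\lceil gu\rceil,\qquad t=g^2k.
\]
Note that $1\le t\le g^3u+g^2<m$.

\subsection{Reducing to a Smaller Board}
Call a block \emph{open} if it has an empty location. Alice begins by following the default rule until exactly $t$ blocks are open. All $m$ blocks are open in a start and each arrival closes at most one, so this moment is reached, and it comes before the last arrival. We call the partial assignment at this moment a \emph{stopping position}.

Fix a stopping position $y$, and let $a_P$ be the number of empty locations of $y$ in $P$. An open block is \emph{heavy} if $a_P\ge3$ and \emph{light} otherwise. Before the game, the players divide every block into $g$ \emph{segments}, numbered $1,\ldots,g$, each of size at most $B/g$ and possibly empty. We assign a \emph{type} to each open block. All heavy blocks have the type $\mathsf H$. A light block has the type $(i,j)$, with $i\le j$, if the set of segments containing its empty locations is $\{i,j\}$. There are $1+g(g+1)/2\le g^2$ types and $g^2k$ open blocks. So we can choose, as a function of $y$, a type $\tau$ and a family $\cK$ of exactly $k$ open blocks of type $\tau$.

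For $r\in\{1,2,3\}$, let $r^+$ and $r^-$ be the successor and predecessor of $r$ in the cycle $1\to2\to3\to1$. For each subfamily $\cZ\subseteq\cK$ we now define a \emph{plan}. It declares each block to be \emph{retained} or \emph{dissolved}, and it specifies a \emph{signature} $z\in\{0,1,2,3\}^{\cP}$ and a \emph{base array} $c\in\{0,1\}^U$. On the filled locations, $c$ agrees with $y$. The rest of the plan is given block by block.

\begin{enumerate}[(a)]
\item Suppose $P\notin\cZ$, and either $P$ is heavy or $(a_P,r_P)=(2,1)$. Then $P$ is retained, $z_P=r_P^+$, and $c$ is 0 on the empty locations of $P$.
\item Suppose $P\notin\cZ$ and (a) does not apply. Then $P$ is dissolved, $z_P=r_P$, and $c$ is 1 on the empty locations of $P$. This case includes all blocks that are not open.
\item Suppose $P\in\cZ$ and $\tau=\mathsf H$. Then $P$ is retained, $z_P=r_P^-$, and $c$ is 0 on the empty locations of $P$.
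\item Suppose $P\in\cZ$ and $\tau=(i,j)$. Then $P$ is dissolved and $z_P=r_P-1$. The array $c$ is 1 on as many of the smallest empty locations of $P$ as are needed to make $w_P(c)=r_P-1$, and 0 on the others.
\end{enumerate}

Case (d) is possible by \eqref{eq:default}: since $a_P\ge1$, the block has at most $r_P-1$ 1's so far, and filling all its empty locations with 1's would give at least $r_P$.

\begin{claim}\label{cl:plan}
The plans have the following properties.
\begin{enumerate}[(i)]
\item If $P$ is retained, then $c$ is 0 on all of $P$, and $a_P\ge z_P\ge1$.
\item If $P$ is dissolved, then $w_P(c)=z_P$.
\item The pair $(z,\tau)$ determines which of the cases {\rm(a)--(d)} applies to each block. For a fixed $y$, the $2^k$ plans have distinct signatures.
\end{enumerate}
\end{claim}

\begin{proof}
A retained block has $a_P\ge r_P$, so by \eqref{eq:default} it contains no 1 in $y$. If it is heavy, then $a_P\ge3\ge z_P$. If not, then $a_P=2$ and $z_P=1^+=2$. This proves (i).

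In case (b) we have $a_P\le r_P$, so $w_P(c)=(r_P-a_P)+a_P=r_P$. In case (d), (ii) holds by definition.

For (iii), observe that $r\ne r^+$ and that neither $r^-$ nor $r-1$ belongs to $\{r,r^+\}$, for each $r\in\{1,2,3\}$. Thus (a) applies exactly when $z_P=r_P^+$, and (b) applies exactly when $z_P=r_P$. The remaining blocks form $\cZ$, so $z$ determines $\cZ$, and $\tau$ distinguishes (c) from (d).
\end{proof}

Each plan gives a new board, as follows. The \emph{pool} $W$ consists of all locations where $c$ is 1, together with segments $i$ and $j$ of every block in case (d). It is contained in the dissolved blocks, and it contains all their empty locations. We have $|W|\le3m+2kB/g$. List $W$ in increasing order and cut it into consecutive \emph{pieces} of size $B$, the last of which may be smaller. The number of pieces is at most
\[
3u+\frac{2k}{g}+1\le5u+\frac2g+1\le6u.
\]
Let $I\subseteq\{1,\ldots,\lfloor6u\rfloor\}$ be the set of indices of those pieces that contain an empty location of $y$. The board $\cP'$ consists of the retained blocks $P$, with the new targets $z_P$, and the pieces indexed by $I$, with target 1.

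\begin{claim}\label{cl:board}
The board $\cP'$ is determined by $\cP$ and $(z,\tau,c,I)$. It has $m'\le\frac43g^3u<m$ blocks, and it contains every empty location of $y$. The partial assignment $y'$ to $U(\cP')$ that has the same empty locations as $y$, and is 0 elsewhere, is a start for $\cP'$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:plan}(iii), $z$ and $\tau$ determine the retained blocks and the blocks in case (d). Together with $c$ they determine the pool and its pieces, and $I$ says which pieces to use. Retained blocks are open, so
\[
m'\le t+6u\le g^3u+g^2+6u\le\tfrac43g^3u<g^6u=m.
\]
Every empty location lies in a retained block or in a piece indexed by $I$; in particular $\cP'$ is nonempty. Each block of $\cP'$ has at least as many empty locations as its target, by Claim~\ref{cl:plan}(i) and the definition of $I$.
\end{proof}

\subsection{Choosing the Plan}
Since $|U|\le mB=g^{12}u$, inequality \eqref{eq:ball} shows that a ball of radius $22u$ in $\{0,1\}^U$ has at most $(\eu g^{12}/22)^{22u}\le g^{264u}$ elements. Fix a coloring $\chi$ of $\{0,1\}^U$ with at most $g^{264u}$ colors in which distinct arrays at distance at most $22u$ have distinct colors.

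The \emph{label} of a plan is the triple $(\tau,\chi(c),I)$. Let $\Lambda$ be the set of all triples consisting of a type, a color and a subset of $\{1,\ldots,\lfloor6u\rfloor\}$. As $u>2$,
\[
|\Lambda|\le g^2\cdot g^{264u}\cdot2^{6u}\le g^{266u}.
\]

\begin{claim}\label{cl:code}
There are a code $\cC\subseteq\{0,1,2,3\}^{\cP}$, with pairwise distances greater than $22u$, and a map $\lambda:\cC\to\Lambda$, such that every stopping position has a plan whose signature $z$ belongs to $\cC$ and whose label is $\lambda(z)$.
\end{claim}

\begin{proof}
We apply Lemma~\ref{lem:code} with $d=\lfloor22u\rfloor$. Each stopping position gives one request $(Z,f)$, in which $Z$ is the set of signatures of its plans and $f$ sends the signature of a plan to the label of that plan. By Claim~\ref{cl:plan}(iii), $f$ is well defined and
\[
|Z|=2^k\ge2^{gu}=2^{16384u}.
\]
There are at most $M=3^{mB}$ stopping positions, counting those reached from all starts, and $4\ln M\le8g^{12}u\le g^{7u}$. By \eqref{eq:ball}, $V\le(3\eu g^6/22)^{22u}\le g^{132u}$. Therefore
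\[
4V^3|\Lambda|\ln M\le g^{(396+266+7)u}=2^{9366u}<|Z|,
\]
and the lemma applies.
\end{proof}

The players fix $\chi$, $\cC$ and $\lambda$ in advance. These depend only on the board.

We can now finish describing Alice's strategy. On reaching the stopping position $y$, she takes a plan provided by Claim~\ref{cl:code}, with signature $z$, base array $c$ and new board $\cP'$. She then runs the fixed protocol for $\cP'$ from the start $y'$. When that protocol tells her to write $\beta$ in location $\ell$, she writes $\beta\oplus c_\ell$ instead.

By Claim~\ref{cl:board}, the two games have the same empty locations. The adversary's bit $b$ in the last location $\ell$ corresponds to the bit $b\oplus c_\ell$ in the game on $\cP'$. Since $c$ agrees with $y$ on the filled locations, the final array is
\[
x=c\oplus x',
\]
where $x'$ is a final array of the protocol for $\cP'$, extended by 0's outside $U(\cP')$. The location filled last is the same in both games.

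\subsection{Analysis of the Protocol}
We first check that the game on $\cP'$ disturbs the plan only slightly.

\begin{claim}\label{cl:noise}
Let $\hat x$ be obtained from $x$ by setting every retained block to 0. Then $\hat x$ is within distance $11u$ of $c$, and
\[
\sum_{P\in\cP}|w_P(x)-z_P|\le11u.
\]
\end{claim}

\begin{proof}
Write $\dev_{\cP'}(x')=\delta_1+\delta_2$, where $\delta_1$ comes from the retained blocks and $\delta_2$ from the pieces. By the induction hypothesis and Claim~\ref{cl:board},
\[
\delta_1+\delta_2\le 3m'/g^3+1\le4u+1.
\]
There are at most $6u$ pieces and each has target 1, so $x'$ has at most $6u+\delta_2$ 1's in the dissolved blocks. As $c$ is 0 on the retained blocks, $\hat x$ and $c$ differ in at most $6u+\delta_2\le 11u$ locations.

On a retained block $x$ agrees with $x'$, so the retained blocks contribute exactly $\delta_1$ to the sum in the claim. For a dissolved block, Claim~\ref{cl:plan}(ii) gives $|w_P(x)-z_P|=|w_P(x)-w_P(c)|\le w_P(x')$, so the dissolved blocks contribute at most $6u+\delta_2$. The total is at most $10u+1\le11u$.
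\end{proof}

Bob's strategy has three steps.

\begin{enumerate}[(1)]
\item He computes the vector of counts $(w_P(x))_{P\in\cP}$. By Claim~\ref{cl:noise}, it differs from $z$ in at most $11u$ coordinates. Distinct words of $\cC$ differ in more than $22u$ coordinates, so $z$ is the only word of $\cC$ that is this close. Bob thus finds $z$, and with it the label $\lambda(z)=(\tau,\chi(c),I)$.
\item From $z$ and $\tau$ he identifies the retained blocks and forms $\hat x$. By Claim~\ref{cl:noise} and the choice of $\chi$, the array $c$ is the only array of color $\chi(c)$ within distance $11u$ of $\hat x$. So he finds $c$.
\item By Claim~\ref{cl:board} he now knows $\cP'$. He computes $x'=x\oplus c$ and outputs the set that the protocol for $\cP'$ prescribes for $x'$.
\end{enumerate}

By the induction hypothesis, this set contains the location filled last and has at most $2B^2$ elements.

It remains to bound the deviation of $x$. We have $z_P=r_P$ for every block that is not open in $y$, and $|z_P-r_P|\le2$ for each of the $t$ open blocks. Claim~\ref{cl:noise} therefore gives
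\[
\dev_{\cP}(x)\le2t+11u\le2g^3u+2g^2+11u\le3g^3u=\frac{3m}{g^3}.
\]
This completes the induction, and proves Theorems~\ref{thm:board} and~\ref{thm:main}. \qed

\section{Consequences for the Variants of Question~\ref{q:main}}\label{sec:variants}

Following \cite{gks}, take $\sigma$ and $b$ to be uniformly random. Let $\tilde C(n)$ be the minimum over all protocols of the expected size of $J(x)$, and let $\tilde H(n)$ be the minimum of the conditional entropy $H(\sigma_n\mid x)$, measured in bits. A protocol is \emph{order oblivious} if each bit that Alice writes depends only on the arriving location and the current partial assignment.

\begin{corollary}\label{cor:variants}
For every $n$, $\tilde C(n)\le2^{169}$ and $\tilde H(n)\le169$. Both bounds are attained by an order oblivious protocol.
\end{corollary}

\begin{proof}
It is shown in \cite{gks} that for every protocol there is an order oblivious protocol whose cost is no larger. Apply this to the protocol of Theorem~\ref{thm:main}. For every final array $x$, the location $\sigma_n$ then lies in a set $J(x)$ of size at most $2^{169}$, which gives both bounds.
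\end{proof}

This answers the expected cost question of \cite{gks} in the negative, and it replaces their entropy bound $O(\log\log n)$ by a constant. By the lower bounds quoted in the introduction, ``order oblivious'' cannot be replaced by ``monotone'' or ``assignment oblivious'' in a protocol of bounded worst case cost.

The main theorem can also be stated without reference to Alice and Bob. If a decision tree reads exactly $n-1$ distinct variables on each path, then each of its leaves is an edge of the hypercube $\{0,1\}^n$.

\begin{corollary}\label{cor:graph}
For every $n$, the hypercube $\{0,1\}^n$ has a subgraph $G$ of maximum degree at most $2^{169}$ such that every decision tree reading exactly $n-1$ distinct variables on each path has a leaf that is an edge of $G$.
\end{corollary}

\begin{proof}
We use the edge set of a protocol, as in \cite{gks}. Take the protocol of Theorem~\ref{thm:main}, and let $G$ consist of all edges described by Alice's partial assignment after $n-1$ arrivals. If $x$ lies on such an edge in direction $\ell$, then $x$ is a possible final array with $\sigma_n=\ell$, so $\ell\in J(x)$. This bounds the degree. Given a decision tree, treat its queries as arrivals and answer them as Alice would. The leaf reached is an edge of $G$.
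\end{proof}

Finally, $C(n)$ is nondecreasing, since in $G_{n}$ the players can use a protocol for $G_{n+1}$ and pretend that location $n+1$ arrived first. By Theorem~\ref{thm:main} it is therefore eventually equal to some constant $C_\infty$. With Szegedy's bound $C(5)\ge3$ \cite{szegedy}, we have $3\le C_\infty\le2^{169}$.

\begin{ques}
What is the value of $C_\infty$?
\end{ques}

\end{document}
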